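# The null space of the pressure form and infinitesimal multiplier rigidity for rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** He and Nie defined a semidefinite form on hyperbolic components, conformal to the pressure form, and showed that it is Riemannian when the Julia sets have dimension greater than one. We compute its null space at every hyperbolic rational map. The null space is zero unless the Julia set lies in a circle, and then it consists exactly of the purely imaginary deformations. This settles all the remaining polynomial components. It also proves the conjecture of He, Lee and Park that McMullen's Weil–Petersson form on Blaschke products is nondegenerate in every degree. The main step is an infinitesimal rigidity theorem for the moduli of multipliers, valid for every rational map that is not a flexible Lattès map.

## 1. Introduction

### 1.1. Setting

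Fix $d\ge2$. A tangent vector to $\mathrm{Rat}_d$ at $f$ is a holomorphic section $v(z)=\partial_tf_t(z)|_{t=0}$ of $f^*T\widehat{\mathbb C}$. It is *trivial* if it is tangent to the conjugacy class of $f$, that is, if
$$v=X\circ f-Df\cdot X$$
for a holomorphic vector field $X$ on $\widehat{\mathbb C}$. Let $T_f$ be the space of tangent vectors modulo trivial ones. It has complex dimension $2d-2$ and is the orbifold tangent space of the moduli space $\mathrm{rat}_d$. Local statements about $\mathrm{rat}_d$ and the polynomial moduli space $\mathrm{poly}_d$ are meant in the orbifold sense, that is, on slices transverse to the conjugacy classes.

Suppose $f$ is hyperbolic, and choose a coordinate with $\infty\notin J(f)$. For $g$ near $f$, let $\phi_g:J(f)\to J(g)$ be the conjugacy given by the holomorphic motion, and let $\delta(g)=\dim_HJ(g)$. Let $\nu_f$ be the equilibrium state of $-\delta(f)\log|f'|$, and put
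$$M_f(g)=\int\log|g'\circ\phi_g|\,d\nu_f,\qquad G_f(g)=\delta(g)M_f(g).$$
The function $G_f$ has a minimum at $f$. Its Hessian there is the form $\|\cdot\|_G^2$ of He and Nie [HN1]. The *pressure form* is $\|\cdot\|_{\mathcal P}^2=\|\cdot\|_G^2/G_f(f)$. Both are positive semidefinite forms on $T_f$.

Now let $f$ be any rational map whose Julia set lies in a circle $C$ (lines count as circles). Let $\sigma$ be the reflection in $C$. Then $\sigma f\sigma=f$, because the two maps agree on $J(f)$. The involution $g\mapsto\sigma g\sigma$ induces an antilinear involution $\sigma_*$ of $T_f$. Its $\pm1$-eigenspaces satisfy
$$T_f=T_f^+\oplus T_f^-,\qquad T_f^-=iT_f^+ .$$

### 1.2. Previous results

- He and Nie [HN1] showed that $\|\cdot\|_G$ is Riemannian on every hyperbolic component of $\mathrm{poly}_d$ other than the central component and the shift locus. They also treated the central component for $d=2$, and asked about the point $z^d$ for $d\ge3$. The published version [HN2] treats the hyperbolic components of $\mathrm{rat}_d$ on which $\delta>1$. The method uses the orbit counting theorem of Oh and Winter [OW].

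- McMullen [Mc2] introduced a Weil–Petersson form on the space of Blaschke products; it is a constant multiple of the pressure form. He, Lee and Park [HLP1] conjectured that it is nondegenerate. Assuming this, they described the null vectors on the quasi-Blaschke component, in analogy with Bridgeman's theorem for quasi-Fuchsian groups [Br]. In [HLP2] they proved the conjecture for $d=2$, and for $d=3$ off an explicit locus. In general degree they proved nondegeneracy in the directions transverse to a foliation and in almost every tangential direction, and showed that the form defines a distance.

- Bianchi and He [BH] extended the form to parabolic families. They showed that it defines a distance on bounded polynomial components, leaving positive definiteness open.

- Outside the flexible Lattès locus, the multipliers determine a rational map up to finitely many choices (McMullen [Mc1]), and so do their moduli (Ji and Xie [JX]). Suitable multipliers are local coordinates at generic points of $\mathrm{rat}_d$ (Gorbovickis [Go]). These results do not give the rank of the differential at a prescribed map, which is what nondegeneracy requires.

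### 1.3. New results

**Theorem A.** *Let $f$ be any hyperbolic rational map of degree $d\ge2$.*

1. *If $J(f)$ is not contained in a circle, then $\|\cdot\|_G$ is positive definite on $T_f$.*
2. *If $J(f)$ is contained in a circle, then the null space of $\|\cdot\|_G$ is exactly $T_f^-$.*

**Corollary B.**

1. *The form $\|\cdot\|_G$ is a Riemannian metric on every hyperbolic component of $\mathrm{poly}_d$ except the shift locus. This includes the central component in every degree.*
2. *On the shift locus it degenerates exactly at the classes of real polynomials with real Julia set. Such classes exist in every degree. The null space there consists of the perturbations with purely imaginary coefficients, and has real dimension $d-1$.*
3. *McMullen's Weil–Petersson form on the space of Blaschke products is positive definite at every point, in every degree.*

For example, among the hyperbolic maps $z^2+c$ the form degenerates exactly on the ray $c<-2$.

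Let $d_G([f],[g])$ be the infimum of the $\|\cdot\|_G$-lengths of piecewise $C^1$ paths of hyperbolic maps from $f$ to $g$.

**Theorem C.** *Let $\mathcal H$ be any hyperbolic component of $\mathrm{rat}_d$.*

1. *The function $-1/\delta$ is strictly plurisubharmonic on $\mathcal H$. The form $\delta^{-1}(\|v\|_{\mathcal P}^2+\|iv\|_{\mathcal P}^2)$ is a Kähler metric on all of $\mathcal H$.*
2. *The function $d_G$ is a distance on $\mathcal H$, and it induces the usual topology.*

Plurisubharmonicity in the weak sense is due to Ransford [Ra]. The strictness in (1) is what is new.

These results follow from a theorem that needs no hyperbolicity. Let $z$ be a repelling periodic point of a rational map $f$, with $f^n(z)=z$. Let $\rho(g)$ be the multiplier of $g^n$ at the continuation of $z$. Put
$$\chi_z=\tfrac1n\log|\rho(f)|,\qquad \vartheta_z(v)=\frac{d\rho(v)}{n\,\rho(f)} .$$
These do not depend on the choice of $n$, and $\vartheta_z$ is a complex linear form on $T_f$. Let $N_f$ be the real vector space of all $v\in T_f$ for which there are $K,K_0\in\mathbb R$ such that
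$$\operatorname{Re}\vartheta_z(v)=K\chi_z+K_0\quad\text{for all but finitely many repelling periodic points }z. \tag{1}$$

**Theorem D.** *Let $f$ be a rational map of degree $d\ge2$ that is not a flexible Lattès map. If $J(f)$ is not contained in a circle, then $N_f=0$. Otherwise $N_f=T_f^-$.*

**Corollary E.** *At every point $[f]\in\mathrm{rat}_d$ outside the flexible Lattès locus, the multipliers of some $2d-2$ repelling cycles are holomorphic local coordinates. If moreover $J(f)$ is not contained in a circle, the moduli of some $4d-4$ repelling multipliers are real-analytic local coordinates.*

Theorem D also applies to parabolic families. Bianchi and He show that the null vectors of their form satisfy (1) with $K_0=0$; see [BH, §1.2]. So their form is positive on every vector with nonzero class in $T_f$, provided $J(f)$ is not contained in a circle. This proviso is automatic for polynomials with a parabolic cycle (see §6.2).

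**Method.** We study periodic orbits that shadow orbits homoclinic to a repelling point, in the coordinate of a Poincaré function. This device comes from Eremenko and van Strien [EvS] and from Ji and Xie [JX]. Differentiating in the parameter produces a term that grows linearly with the time spent near the repelling point. Isolating such a term is an idea from [Br], also used in [HN1]. Here it occurs in an exact identity (§3), so no orbit counting is needed. We then construct a vector field that trivializes the deformation (§4). The earlier nondegeneracy results are not used.

## 2. Poincaré functions

In §§2–5, $f$ is any rational map of degree $d\ge 2$ and $J=J(f)$. We let $(f_t)$ be a holomorphic family, for $t$ near $0\in\mathbb C$, with $f_0=f$ and tangent vector $v$. A dot denotes $\partial_t$ at $t=0$. An omitted subscript $t$ means $t=0$.

A map is *exceptional* if it is conjugate to $z^{\pm d}$ or to a Chebyshev polynomial up to sign, or if it is a Lattès map. A map is exceptional if and only if some iterate is [Mi2]. Besides basic facts from [Mi1], we use three classical theorems.

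- **Smooth curves** ([EvS, Corollary 1 and the paragraph after it]; see also [BE]). If a nonempty relatively open subset of $J$ lies in a smooth curve, then $J$ lies in a circle.
- **Ritt's theorem** [Ri]. Let $F$ be rational of degree at least two. If a nonconstant periodic meromorphic function $L$ on $\mathbb C$ satisfies $L(\lambda w)=F(L(w))$ with $|\lambda|>1$, then $F$ is exceptional.
- **Gross's star theorem** [Ne, Ch. XI]. Let $L$ be nonconstant and meromorphic on $\mathbb C$. A holomorphic branch of $L^{-1}$ near $z\in\mathbb C$ continues analytically along almost every ray issuing from $z$.

Call a repelling periodic point *good* if it is not in the forward orbit of a critical point. Each critical orbit contains at most one cycle, so all but finitely many repelling periodic points are good.

Fix a good point $p$ and an integer $k\geq 1$ with $f^k(p)=p$. Choose the coordinate on the sphere so that $\infty$ is not in the backward orbit of $p$. Put $F_t=f_t^k$. Let $p_t$ be the continuation of $p$, and put
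$$\lambda_t=F_t'(p_t),\qquad \alpha=\dot\lambda/\lambda=k\,\vartheta_p(v).$$
Koenigs linearization with parameters gives maps $L_t:\mathbb C\to\widehat{\mathbb C}$, jointly holomorphic in $(t,w)$, with
$$L_t(0)=p_t,\qquad L_t'(0)\ne0,\qquad L_t(\lambda_tw)=F_t(L_t(w)). \tag{2}$$
The image of $L$ is $\widehat{\mathbb C}\setminus E$, where $E$ is the set of points with finite backward orbit. The set $E$ has at most two points, each a superattracting fixed point of $F^2$. Put
$$A=L^{-1}(p),\qquad S=\bigcup_{m\ge0}\lambda^{-m}A=L^{-1}\Big(\bigcup_{m\ge0}F^{-m}(p)\Big),\qquad \tilde J=L^{-1}(J).$$
Since $L$ is open, $S$ is dense in $\tilde J$, and $\tilde J$ has no isolated points. In particular $A\neq\{0\}$. As $\lambda A\subset A$, the set $A$ is infinite.

Because $p$ is good, $F^m$ has no critical point in $F^{-m}(p)$. By (2), $L'\ne0$ on $A$. So for each $b\in A$ the implicit function theorem gives a unique germ $h_{b,t}(w)$, holomorphic at $(t,w)=(0,0)$, with
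$$L_t\circ h_{b,t}=L_t,\qquad h_{b,0}(0)=b. \tag{3}$$
Put
$$b_t=h_{b,t}(0),\qquad \ell_{b,t}=\log h_{b,t}'$$
for some branch of the logarithm. Choose $r_b>0$ so that $h_{b,t}$ and $\ell_{b,t}$ are holomorphic on a neighbourhood of $\{|w|\le r_b\}$ for small $t$.

We will use two substitutions.

- **Rescaling.** For $s\in\mathbb C$, replacing $L_t(w)$ by $L_t(e^{st}w)$ preserves (2), $L$ and $\alpha$. It replaces $\dot b$ by $\dot b-sb$ for every $b\in A$.
- **Rotation.** Replacing $t$ by $it$ replaces $v$ by $iv$ and multiplies every dotted quantity by $i$.

## 3. An identity along homoclinic orbits

**Lemma 3.1.** *Suppose $v$ satisfies (1) with constants $K,K_0$. Let $b\in A$, $a\in A\setminus\{0\}$ and $m\ge0$. If $x=\lambda^{-m}a$ satisfies $|x|<r_b$, then*
$$\operatorname{Re}\Big[\dot\ell_b(x)-K\ell_b(x)+\Big(\frac{\dot a}{a}-m\alpha\Big)\,x\,\ell_b'(x)\Big]=0. \tag{4}$$

*Proof.* We first show that
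$$\operatorname{Re}\big[\dot\ell_e(0)-K\ell_e(0)\big]=0\qquad\text{for all }e\in A. \tag{5}$$
This is clear for $e=0$, since $h_{0,t}$ is the identity. Let $e\ne0$. For large $n$ and all $t$ in a fixed small disc, $\lambda_t^{-n}h_{e,t}$ is a contraction of $\{|w|\le r_e\}$ into itself. Its fixed point $w_n(t)$ is holomorphic in $t$ and tends to $0$ uniformly. By Cauchy's estimate, $\dot w_n\to0$.

By (2) and (3),
$$F_t^n\circ L_t\circ(\lambda_t^{-n}h_{e,t})=L_t .$$
So $z_n(t)=L_t(w_n(t))$ is a fixed point of $F_t^n$ with multiplier $\lambda_t^n/h_{e,t}'(w_n(t))$. It is repelling for large $n$, and
$$kn\,\vartheta_{z_n}(v)=n\alpha-\dot\ell_e(0)+o(1),\qquad kn\,\chi_{z_n}=n\log|\lambda|-\operatorname{Re}\ell_e(0)+o(1).$$
Since $e\ne0$, we have $w_n\ne0$. Thus $z_n\to p$, and $z_n\ne p$ for large $n$. Hence (1) applies to $z_n$ for all large $n$, and gives
$$n\big(\operatorname{Re}\alpha-K\log|\lambda|-kK_0\big)=\operatorname{Re}\big[\dot\ell_e(0)-K\ell_e(0)\big]+o(1).$$
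The right side is bounded, so the left side is zero. This proves (5).

Now consider the germ
$$g_t(w)=\lambda_t^m\,h_{b,t}\big(\lambda_t^{-m}h_{a,t}(w)\big).$$
By (2) and (3), $L_t\circ g_t=L_t$. So $e=g_0(0)$ lies in $A$, and $g_t=h_{e,t}$. With $x_t=\lambda_t^{-m}a_t$, the chain rule gives
$$\ell_{e,t}(0)=\ell_{b,t}(x_t)+\ell_{a,t}(0)\pmod{2\pi i}.$$
Subtract (5) for $a$ from (5) for $e$, and use $\dot x=(\dot a/a-m\alpha)x$. This gives (4). ∎

**Lemma 3.2.** *Let $U,V$ be holomorphic on $\{|x|<r\}$. Let $|x_0|<r$ and $|\lambda|>1$. If*
$$\operatorname{Re}\big[U(\lambda^{-m}x_0)+mV(\lambda^{-m}x_0)\big]=0\quad\text{for all }m\ge0,$$
*then $\operatorname{Re}V(x_0)=0$.*

*Proof.* Write $U=\sum U_jx^j$, $V=\sum V_jx^j$ and $\xi=|\lambda|/\lambda$. Put
$$u_j(m)=\operatorname{Re}(U_jx_0^j\xi^{jm}),\qquad v_j(m)=\operatorname{Re}(V_jx_0^j\xi^{jm}).$$
The hypothesis reads $\sum_j|\lambda|^{-jm}(u_j(m)+mv_j(m))=0$.

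There are integers $m_i\to\infty$ with $\xi^{m_i}\to1$. Then $u_j(m+m_i)\to u_j(m)$, and likewise for $v_j$. So if one of these sequences tends to $0$ as $m\to\infty$, it vanishes identically.

Suppose that $u_l$ and $v_l$ vanish identically for all $l<j$. Multiplying the hypothesis by $|\lambda|^{jm}$ gives
$$u_j(m)+mv_j(m)=O(m|\lambda|^{-m}).$$
As $u_j$ is bounded, $v_j(m)\to0$, so $v_j\equiv0$. Then $u_j(m)\to0$, so $u_j\equiv0$. By induction all the $v_j$ vanish, and $\operatorname{Re}V(x_0)=\sum_jv_j(0)=0$. ∎

The two cases of Theorem D will be handled together through the following hypothesis.

> **(H)** $v\in N_f$, and either $iv\in N_f$ or $J$ is not contained in a circle.

**Lemma 3.3.** *Assume (H), and let $b\in A$.*

1. *If $\ell_b$ is not constant, then $\alpha=0$.*
2. *If $\ell_b$ is constant, then $\dot\ell_b$ is constant.*

*Proof.* In case (1) put $H(x)=\alpha x\ell_b'(x)$. In case (2) put $H(x)=\dot\ell_b(x)-\dot\ell_b(0)$. In both cases $H(0)=0$, and it suffices to show $H\equiv0$. We claim that
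$$\operatorname{Re}H=0\quad\text{on }\tilde J\cap\{|x|<r_b\}. \tag{6}$$

In case (1), let $x_0=\lambda^{-m_0}a$ with $a\in A\setminus\{0\}$, $m_0\ge0$ and $|x_0|<r_b$. By (4), Lemma 3.2 applies with
$$U(x)=\dot\ell_b(x)-K\ell_b(x)+(\dot a/a-m_0\alpha)\,x\ell_b'(x),\qquad V=-H.$$
So $\operatorname{Re}H(x_0)=0$. In case (2), equation (4) says that $\operatorname{Re}\dot\ell_b$ takes the same value at all such points $x_0$. Since $S\setminus\{0\}$ is dense in $\tilde J$ and $0\in\tilde J$, (6) follows in both cases.

If $iv\in N_f$, rotation shows that $\operatorname{Re}(iH)$ also vanishes on $\tilde J$ near $0$. Then $H\equiv0$ by the identity theorem.

Otherwise $J$ is not contained in a circle. If $H\not\equiv0$, then $H$ is not constant, so there is $x\in\tilde J$ close to $0$ with $H'(x)\ne0$. Near $x$, the set $\{\operatorname{Re}H=0\}$ is a real-analytic arc and $L$ is univalent. By (6), a nonempty relatively open subset of $J$ lies in a smooth curve. So $J$ lies in a circle, a contradiction. ∎

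## 4. A criterion for triviality

**Lemma 4.1.** *Let $\Phi$ be meromorphic on $\mathbb C$. Suppose that $\Phi(x)=\Phi(x')$ whenever $x,x'\in S$ and $L(x)=L(x')$. Then $\Phi=\varphi\circ L$ for a meromorphic function $\varphi$ on $\widehat{\mathbb C}\setminus E$.*

*Proof.* Let $\Delta$ be a disc about $0$ on which $L$ is univalent. Let $B\subset L(\Delta)$ be a Euclidean disc centred at $p$. Define $\varphi_0=\Phi\circ(L|_\Delta)^{-1}$ on $B$.

*Step 1: every component $\Omega$ of $L^{-1}(B)$ meets $\tilde J$.*

Let $Q\subset B\cap J$ be a compact neighbourhood of $p$ in $J$. Some iterate of $f$ maps $Q$ onto $J$, and $\dim_HJ>0$ [Be, §10.3]. So $Q$ has positive dimension, and therefore positive logarithmic capacity. Let $u$ be the Green potential in $B$ of the equilibrium measure of $Q$. It is positive and bounded on $B$, harmonic on $B\setminus Q$, and tends to $0$ at $\partial B$.

Suppose $\Omega\cap\tilde J=\emptyset$. Define $\tilde u=u\circ L$ on $\Omega$ and $\tilde u=0$ elsewhere. Since $L(\partial\Omega)\subset\partial B$, the function $\tilde u$ is continuous. It is nonnegative, and harmonic where it is positive. So it is a bounded subharmonic function on $\mathbb C$, hence constant. But $\tilde u>0$ on $\Omega$, while $\tilde u(0)=0$ because $0\in\tilde J$. This is a contradiction.

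*Step 2: $\Phi=\varphi_0\circ L$ on $L^{-1}(B)$.*

The set $S$ is a union of fibres of $L$. So by hypothesis the identity holds on $S\cap L^{-1}(B)$. By Step 1, this set has an accumulation point in every component of $L^{-1}(B)$. The identity theorem applies.

*Step 3: $\Phi$ is constant on every fibre of $L$.*

Suppose $L(w_1)=L(w_2)=z\in\mathbb C$ and neither $w_j$ is critical for $L$. Let $\psi_j$ be the branch of $L^{-1}$ with $\psi_j(z)=w_j$. The directions of the rays from $z$ that meet $B$ have positive measure. By Gross's theorem, both $\psi_1$ and $\psi_2$ continue analytically along one such ray.

Near a point of this ray in $B$, Step 2 gives $\Phi\circ\psi_1=\varphi_0=\Phi\circ\psi_2$. Continuing back along the ray, we get $\Phi(w_1)=\Phi(w_2)$. Since $L$ is open, every pair of points in a fibre is a limit of pairs of this kind. This proves Step 3.

Thus $\Phi=\varphi\circ L$ for a map $\varphi:\widehat{\mathbb C}\setminus E\to\widehat{\mathbb C}$, which is continuous because $L$ is open. Local inverses of $L$ show that $\varphi$ is meromorphic on a punctured neighbourhood of each point. Hence it is meromorphic. ∎

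**Proposition 4.2.** *If $\alpha=0$ and $\dot a=0$ for all $a\in A$, then $v$ is trivial.*

*Proof.* Put $Y=\dot L$, a holomorphic section of $L^*T\widehat{\mathbb C}$. Write $v_m=\partial_tF_t^m|_{t=0}$. Differentiating $L_t(a_t)=p_t$ gives $Y(a)=\dot p$ for all $a\in A$. Since $\dot\lambda=0$, differentiating the iterates of (2) gives
$$Y(\lambda^mw)=v_m(L(w))+DF^m\cdot Y(w). \tag{7}$$

Let $x,x'\in S$ with $L(x)=L(x')=z$. Choose $m$ with $F^m(z)=p$. Then $Y(\lambda^mx)=\dot p=Y(\lambda^mx')$, and $DF^m$ is invertible at $z$. By (7), $Y(x)=Y(x')$.

Write $Y=\Phi\,\partial_z$ with $\Phi$ meromorphic. As $\infty\notin L(S)$, Lemma 4.1 applies to $\Phi$. It gives a meromorphic vector field $X$ on $\widehat{\mathbb C}\setminus E$ with $Y=X\circ L$. The spherical norm of $Y$ is locally bounded and $L$ is open, so $X$ has no poles. By (7),
$$X\circ F^m=v_m+DF^m\cdot X\qquad(m\ge1). \tag{8}$$

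We extend $X$ across a point of $E$. Use a Böttcher coordinate there, in which $F^2(z)=z^D$ with $D\ge2$. In this coordinate (8) reads
$$X(z^D)=v_2(z)+Dz^{D-1}X(z).$$
Let $M(r)=\max_{|z|=r}|X(z)|$. There are $r_0\in(0,1)$ and $C_0$ such that
$$M(r^D)\le C_0+\tfrac12M(r)\qquad(0<r\le r_0).$$
Since $M$ is bounded on $[r_0^D,r_0]$, it is bounded on $(0,r_0]$. So the singularity is removable, and $X$ is holomorphic on $\widehat{\mathbb C}$.

Finally, let $z$ be any repelling periodic point of $f$, with continuation $z_t$. Choose $m$ with $F^m(z)=z$. Differentiating $F_t^m(z_t)=z_t$ gives $\dot z=v_m(z)+DF^m\cdot\dot z$. By (8), $X(z)$ solves the same equation. The multiplier is not $1$, so $X(z)=\dot z$.

The continuation of $f(z)$ is $f_t(z_t)$. Differentiating, we get
$$X(f(z))=v(z)+Df\cdot X(z).$$
This holds at infinitely many points, and therefore identically. ∎

## 5. Proof of Theorem D

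**Proposition 5.1.** *If $f$ is not a flexible Lattès map and (H) holds, then $v$ is trivial.*

### 5.1. Proof for nonexceptional maps

Let $p$ be any good point. We claim that some $\ell_b$ is not constant.

Otherwise every $h_b$ is affine. Since $A$ is infinite, the group $\Gamma$ of affine maps $\gamma$ with $L\circ\gamma=L$ is then infinite. If $\Gamma$ contained no nontrivial translation, it would be abelian and its elements would have a common fixed point. Its order would then be at most the local degree of $L$ at that point. So $L$ is periodic. By Ritt's theorem $F$ is exceptional, and hence so is $f$. This contradiction proves the claim.

By Lemma 3.3(1), $\vartheta_p(v)=\alpha/k=0$. This holds for every good point $p$. Therefore both $v$ and $iv$ satisfy (1) with $K=K_0=0$.

Now fix a good point $p$, and fix $b\in A$ with $\ell_b$ not constant. Let $a\in A\setminus\{0\}$. Lemma 3.1, applied to $v$ and to $iv$, gives
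$$\dot\ell_b(x)+\frac{\dot a}{a}\,x\ell_b'(x)=0$$
at $x=\lambda^{-m}a$ for all large $m$. By the identity theorem this holds for all $x$ near $0$. So $s=\dot a/a$ does not depend on $a$. After rescaling by $s$, we have $\dot a=0$ for all $a\in A$. Proposition 4.2 shows that $v$ is trivial. ∎

### 5.2. Proof for exceptional maps

We recall the structure of exceptional maps [Mi2, §§2–5]. There is a discrete group $\Gamma$ of orientation-preserving isometries of $\mathbb C$ whose translation subgroup $\Lambda$ has rank $1$ or $2$ and finite index. There is a meromorphic function $\pi$, with finitely many critical values, whose fibres are the $\Gamma$-orbits and which satisfies
$$f(\pi(w))=\pi(\mu w+\mu_0),\qquad |\mu|>1,\quad \mu\Lambda\subset\Lambda .$$
The Lattès maps are those of rank $2$. For these, $[\Gamma:\Lambda]\ge2$ and all periodic points are repelling. The flexible ones are those with $[\Gamma:\Lambda]=2$ and $\mu\in\mathbb Z$. Since $\mu\Lambda\subset\Lambda$, the condition $\mu\in\mathbb Z$ is equivalent to $\mu\in\mathbb R$.

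**Choice of $p$.** Take a good point $p=\pi(w_0)$ that is not a critical value of $\pi$, with $f^k(p)=p$. Composing the $k$-th iterate of $w\mapsto\mu w+\mu_0$ with a suitable $\gamma_0\in\Gamma$ gives a lift of $F$ that fixes $w_0$. So $\lambda=\gamma_0'\mu^k$. After translating $w_0$ to $0$ we may take $L=\pi$. By (2), $\lambda\Gamma\lambda^{-1}\subset\Gamma$.

If the rank and the index are both $2$, then $\mu\notin\mathbb R$ by hypothesis. In that case choose $k$ large with $\mu^k\notin\mathbb R$, and choose $p$ among the $d^k+1$ fixed points of $f^k$. Then $\lambda=\pm\mu^k\notin\mathbb R$. If the index exceeds $2$, then $\Gamma$ contains a rotation of order at least $3$. So we may assume:
$$\text{if $\Lambda$ has rank 2, then $\lambda\notin\mathbb R$ or $\gamma'\notin\mathbb R$ for some $\gamma\in\Gamma$.} \tag{9}$$

**A cocycle.** The germs $h_b$ are exactly the elements of $\Gamma$. So each $\ell_b$ is constant. By Lemma 3.3(2), $\dot h_b'=h_b'\dot\ell_b$ is constant too.

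Put $Z=\dot L/L'$, a meromorphic function on $\mathbb C$. We regard it as a vector field and write $\gamma^*Z=(Z\circ\gamma)/\gamma'$. For $\gamma=h_b$, differentiating (3) gives
$$c_\gamma:=Z-\gamma^*Z=\dot h_b/\gamma' . \tag{10}$$
Thus $c_\gamma$ is a polynomial of degree at most one. Differentiating (2) gives
$$W(w):=\frac{Z(\lambda w)}{\lambda}-Z(w)+\alpha w=\frac{\dot F(L(w))}{F'(L(w))\,L'(w)} .$$
The last expression shows that $\gamma^*W=W$ for all $\gamma\in\Gamma$.

For $\omega\in\Lambda$ we have $c_\omega(w)=Z(w)-Z(w+\omega)$. The periodicity of $W$ gives
$$\lambda^{-1}c_{\lambda\omega}(\lambda w)-c_\omega(w)=\alpha\omega. \tag{11}$$
The slope $c_\omega'$ is additive in $\omega$. By (11) it vanishes on $(\lambda-1)\Lambda$, which has finite index in $\Lambda$. So each $c_\omega$ is a constant, and it is additive in $\omega$. We can therefore write
$$c_\omega=s_1\omega+s_2\bar\omega,$$
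with $s_2=0$ if the rank is $1$.

Now (11) becomes $s_2(\bar\lambda/\lambda-1)\bar\omega=\alpha\omega$ for all $\omega\in\Lambda$. Hence
$$\alpha=0,\qquad s_2(\bar\lambda-\lambda)=0.$$
Similarly, for $\gamma\in\Gamma$ with $\gamma'=\zeta$,
$$-c_\gamma'\,\omega=c_\gamma(w)-c_\gamma(w+\omega)=c_\omega-\zeta^{-1}c_{\zeta\omega}=s_2(1-\bar\zeta/\zeta)\bar\omega .$$
Hence $c_\gamma'=0$ and $s_2(\bar\zeta-\zeta)=0$. By (9), $s_2=0$ in all cases.

**Conclusion.** Rescale by $s_1$. This replaces $Z(w)$ by $Z(w)+s_1w$. Now $Z$ is $\Lambda$-periodic, and every $c_\gamma$ is still constant. Let $Z_0$ be the average of $\gamma^*Z$ over the finite group $\Gamma/\Lambda$. Then $Z_0$ is $\Gamma$-invariant, and $Z=Z_0+\kappa$ for a constant $\kappa$. Thus
$$W(w)=\lambda^{-1}Z_0(\lambda w)-Z_0(w)+(\lambda^{-1}-1)\kappa .$$
The vector field $\lambda^{-1}Z_0(\lambda w)$ is $\Gamma$-invariant because $\lambda\Gamma\lambda^{-1}\subset\Gamma$. So the constant vector field $\kappa$ is $\Gamma$-invariant, and therefore so is $Z$.

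By (10), $\dot h_b=0$, and so $\dot b=0$, for all $b\in A$. Proposition 4.2 shows that $v$ is trivial. This completes the proof of Proposition 5.1. ∎

### 5.3. Theorem D and Corollary E

*Proof of Theorem D.* If $J$ is not contained in a circle, every $v\in N_f$ satisfies (H). So $N_f=0$.

Suppose $J$ lies in a circle, with reflection $\sigma$. Every repelling periodic point $z$ of $f$ is fixed by $\sigma$. So its multiplier function satisfies $\rho(\sigma g\sigma)=\overline{\rho(g)}$, and
$$\vartheta_z(\sigma_*v)=\overline{\vartheta_z(v)}. \tag{12}$$
Hence $\operatorname{Re}\vartheta_z$ vanishes on $T_f^-$, and $T_f^-\subset N_f$.

Conversely, let $v=v^++v^-\in N_f$ with $v^\pm\in T_f^\pm$. Then $v^+=v-v^-\in N_f$, and $iv^+\in T_f^-\subset N_f$. So $v^+$ satisfies (H), and $v^+=0$ by Proposition 5.1. ∎

*Proof of Corollary E.* If $\vartheta_z(v)=0$ for all $z$, then $v$ and $iv$ lie in $N_f$, so $v=0$ by Proposition 5.1. Thus the $\vartheta_z$ span the complex dual of $T_f$. If $J$ is not contained in a circle, Theorem D shows that the $\operatorname{Re}\vartheta_z$ span the real dual. In each case, choose a basis and apply the inverse function theorem. ∎

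## 6. The pressure form

### 6.1. Proof of Theorem A

Let $f$ be hyperbolic. We use standard thermodynamic formalism; see [PP, Chapters 3–4], [Ru] and [Mc2, §2].

The pressure $\Pr$ is real-analytic on each space of Hölder functions on $J(f)$. Its derivative at $u$ is integration against the equilibrium state of $u$. Its second derivative is the asymptotic covariance $\operatorname{Cov}_u$, which is positive semidefinite. If $\varphi$ has mean zero for the equilibrium state of $u$, then $\operatorname{Cov}_u(\varphi,\varphi)=0$ if and only if $\varphi$ has sum zero over every cycle in $J(f)$.

For $g$ near $f$ put
$$u_g=-\delta(g)\log|g'\circ\phi_g| .$$
The map $g\mapsto u_g$ is real-analytic with values in a space of Hölder functions on $J(f)$. Bowen's formula says that $\Pr(u_g)=0$. Differentiating this twice along a real path $f_t$ with tangent vector $v$ gives
$$\int\dot u\,d\nu_f=0,\qquad \operatorname{Cov}_{u_f}(\dot u,\dot u)=-\int\ddot u\,d\nu_f=\frac{d^2}{dt^2}\Big|_{t=0}G_f(f_t)=\|v\|_G^2 .$$
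Pressure and covariance are invariant under the conjugacies $\phi_g$. So for $g$ near $f$ and $v$ tangent at $g$,
$$\|v\|_G^2=\operatorname{Cov}_{u_g}\big(du_g(v),du_g(v)\big). \tag{13}$$
In particular the form is real-analytic.

By the criterion for vanishing covariance, a vector $v$ at $f$ is null if and only if
$$d\delta(v)\,\chi_z+\delta(f)\operatorname{Re}\vartheta_z(v)=0\quad\text{for every periodic }z\in J(f). \tag{14}$$
This reduction is the one in [HN1]. It shows that every null vector lies in $N_f$. A hyperbolic map is not a Lattès map, so Theorem D gives part (1). In part (2), it shows that the null space is contained in $T_f^-$.

Conversely, let $v\in T_f^-$. Since $\delta(\sigma g\sigma)=\delta(g)$, we have $d\delta(v)=0$. By (12), $\operatorname{Re}\vartheta_z(v)=0$ for all $z$. So (14) holds. ∎

### 6.2. Proof of Corollary B

Let $P$ be a polynomial of degree $d$. If $X=x_2z^2+x_1z+x_0$ with $x_2\ne0$, then $X\circ P-P'X$ has degree $2d$. So a polynomial perturbation of degree at most $d$ is trivial only if it comes from an affine conjugacy. The tangent space of $\mathrm{poly}_d$ at $[P]$ is therefore a subspace of $T_P$, of complex dimension $d-1$.

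By Theorem A, we need only consider polynomials whose Julia set lies in a circle $C$.

**The case $\infty\notin C$.** The point $\sigma(\infty)$ is finite and totally invariant. So we may assume that $P=z^d$ and $\sigma(z)=1/\bar z$. Every tangent vector of $\mathrm{poly}_d$ at $P$ is represented by some $v=\sum_{j=2}^da_jz^{d-j}$. Differentiating $\sigma\circ(P+tv)\circ\sigma$ for real $t$ gives
$$v+\sigma_*v=\sum_{j=2}^d\big(a_jz^{d-j}-\bar a_jz^{d+j}\big).$$
If $v$ is null, this vector is trivial. So it equals
$$x_2(z^{2d}-d\,z^{d+1})+x_1(1-d)z^d+x_0(1-d\,z^{d-1})$$
for some $x_0,x_1,x_2$. The coefficients of $z^{d+1}$, $z^d$ and $z^{d-1}$ give $x_2=x_1=x_0=0$. Hence $v=0$.

**The case $\infty\in C$.** After an affine conjugacy, $J(P)\subset\mathbb R$ and $P$ is real. The complement of $J(P)$ is connected, so the Fatou set is the basin of infinity. (Thus in neither case can $P$ have a parabolic cycle.) If $P$ is hyperbolic, it lies in the shift locus.

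The involution $\sigma_*$ conjugates the coefficients of a polynomial perturbation. By Theorem A, the null space is as stated in (2).

Such polynomials exist in every degree. Take $P=2\mathsf T_d$, where $\mathsf T_d(\cos\theta)=\cos d\theta$. Then $P^{-1}([-1,1])\subset[-1,1]$, so $J(P)\subset[-1,1]$. The finite critical values lie in $\{\pm2\}$. They escape, because $|P(x)|\ge2|x|$ for real $|x|\ge1$. This proves (1) and (2).

For (3), the Blaschke products in McMullen's space are hyperbolic, their Julia set is the unit circle, and they commute with $\sigma(z)=1/\bar z$. So tangent vectors to this space lie in $T_f^+$, where the pressure form is positive definite by Theorem A. The Weil–Petersson form is a positive constant multiple of the pressure form [Mc2]. ∎

### 6.3. Proof of Theorem C(1)

Let $(f_t)$ be a holomorphic disc through $f$ with tangent vector $v$. We have $1/\delta=M_f/G_f$. The function $t\mapsto M_f(f_t)$ is harmonic, because $f_t'(\phi_{f_t}(z))$ is holomorphic and nonzero in $t$ for each $z\in J(f)$. Also $dG_f=0$ at $f$. Therefore
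$$\Delta_t\Big(-\frac1{\delta(f_t)}\Big)\Big|_{t=0}=\frac{M_f(f)}{G_f(f)^2}\,\Delta_tG_f(f_t)\Big|_{t=0}=\frac{\|v\|_{\mathcal P}^2+\|iv\|_{\mathcal P}^2}{\delta(f)} .$$
Since $T_f^-\cap iT_f^-=0$, Theorem A shows that $v$ and $iv$ cannot both be null unless $v=0$ in $T_f$. So $-1/\delta$ is strictly plurisubharmonic. The right side is four times its Levi form, and is therefore a Kähler metric. ∎

### 6.4. Proof of Theorem C(2)

Fix a hyperbolic map $f$ and three distinct repelling periodic points $z_1,z_2,z_3$. Let $\Sigma$ be the set of maps $g$ near $f$ for which the continuation of each $z_j$ equals $z_j$. Möbius transformations act simply transitively on triples of distinct points. So $\Sigma$ is a complex submanifold transverse to the conjugacy classes, and $T_g\Sigma\cong T_g$.

Let $B_r$ be the ball of radius $r$ about $f$ in a chart of $\Sigma$.

**Claim.** For each small $r>0$, the paths in $\overline{B_{2r}}$ from $f$ to $\partial B_{2r}$ have length bounded below by a positive constant.

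If $J(f)$ is not contained in a circle, the form is positive definite near $f$ and the claim is clear.

Suppose $J(f)\subset C$. The involution $g\mapsto\sigma g\sigma$ preserves $\Sigma$ near $f$. Its fixed set $R$ is a submanifold with $T_fR=T_f^+$. If $g\in\Sigma$ and $J(g)$ lies in a circle, then that circle contains $z_1,z_2,z_3$. So it equals $C$, and $g\in R$. By Theorem A, the form is positive definite on $\Sigma\setminus R$.

Let $e_1,\dots,e_{2d-2}$ be a basis of $T_fR$, and put $\varphi_j=du_f(e_j)$. Let $m_g$ be the equilibrium state of $u_g$ on $J(f)$. Define $\beta:\Sigma\to\mathbb R^{2d-2}$ by
$$\beta_j(g)=\int\varphi_j\,dm_g .$$
Then $d\beta_j(v)=\operatorname{Cov}_{u_g}(\varphi_j,du_g(v))$ for $v\in T_g\Sigma$. As in the Cramér–Rao inequality, Cauchy–Schwarz and (13) give a constant $C_1$ with
$$|d\beta(v)|\le C_1\|v\|_G\quad\text{near }f.$$
The matrix $(d\beta_j(e_l))$ at $f$ is the Gram matrix of the form on $T_f^+$. It is invertible by Theorem A. So $\beta$ is injective on $R\cap\overline{B_{2r}}$ for small $r$.

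By compactness there is $\eta>0$ such that the compact set
$$\Xi=\{g\in\overline{B_{2r}}\setminus B_r:\ |\beta(g)-\beta(f)|\le\eta\}$$
is disjoint from $R$. On $\Xi$ the form is positive definite, so $\|v\|_G\ge C_2|v|$ there for some $C_2>0$.

Consider a path in $\overline{B_{2r}}$ from $f$ to $\partial B_{2r}$. If $|\beta-\beta(f)|>\eta$ somewhere on it, its length is at least $\eta/C_1$. Otherwise its part after the last visit to $\partial B_r$ lies in $\Xi$, and has length at least $C_2r$. This proves the claim.

Now take any piecewise $C^1$ path of hyperbolic maps starting at $f$. Conjugate it by the path of Möbius transformations that keeps the continuations of $z_1,z_2,z_3$ in place. This does not change its length. The new path starts at $f$ and stays in $\Sigma$ at least until it reaches $\partial B_{2r}$. By the claim, $d_G([f],[g])$ is bounded below by a positive constant for all classes $[g]$ that have no representative in $B_{2r}$.

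The images of the balls $B_{2r}$ form a neighbourhood basis of $[f]$ in the Hausdorff space $\mathrm{rat}_d$. So $d_G$ separates points, and convergence for $d_G$ implies convergence in the usual topology. The converse holds because the form is continuous. ∎
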